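\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theoremC*}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
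\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bmu}{\boldsymbol{\mu}}

\title{Affine Fano varieties without cylinders at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an ample prime divisor on a projective threefold $X$ such that $(X,S)$ is purely log terminal. We show that if the boundary has no polar cylinder, then $\Aut(X,S)$ has finite index in $\Aut(X\setminus S)$, and that the two groups are equal when $S$ is Cartier. The same holds for equisingular pairs of any dimension. Without equisingularity, both assertions fail for affine Fano varieties in every dimension greater than three.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

We work over the field of complex numbers.

Let $S$ be an ample prime divisor on a normal projective variety $X$. It is an old problem to decide when
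\begin{equation}
\label{eq:main}
\Aut(X\setminus S)=\Aut(X,S).
\end{equation}
Cheltsov, Dubouloz and Park studied it in \cite{CDP} for \emph{affine Fano varieties}. These are the complements $X\setminus S$ for which $X$ is $\QQ$-factorial of Picard rank $1$, the pair $(X,S)$ is purely log terminal (plt), and $-(K_X+S)$ is ample. By \cite[Theorem~B]{CDP}, such a variety is super-rigid, and in particular satisfies \eqref{eq:main}, provided that
$$
\alpha\left(S,\Diff_S(0)\right)\geqslant 1.
$$
This is a strong requirement. It fails for every smooth cubic surface, so it does not reach the following problem, which is listed as open in \cite{BPV}.

\begin{conjecture}[{\cite[Conjecture~1.1]{CDP}, \cite[Conjecture~4.18]{CPPZ}}]
\label{conjecture:cubics}
The equality \eqref{eq:main} holds when $S$ is a smooth hyperplane section of a smooth cubic threefold $X$, and when $S$ is a smooth cubic surface in $X=\PP^3$.
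\end{conjecture}

In the opposite direction, \cite[Theorem~C]{CDP} shows that \eqref{eq:main} fails for the complement of a Du Val del Pezzo hypersurface that contains an anticanonical polar cylinder. The purpose of this article is to find out to what extent cylinders in the boundary are the only obstruction. We allow arbitrary plt singularities, and we need neither the Fano condition nor the condition on the Picard rank.

\begin{definition}
\label{definition:completion}
A \emph{completion} of an affine variety $U$ of dimension at least $2$ is a pair $(X,S)$, where $X$ is a normal projective variety containing $U$, the complement $S=X\setminus U$ is an ample $\QQ$-Cartier prime divisor, and $(X,S)$ is plt in a neighbourhood of $S$.
\end{definition}

\begin{definition}
\label{definition:cylinder}
A \emph{polar cylinder} in the boundary of $(X,S)$ is an open subset $V\cong Z\times\Af^1$ of $S$, with $Z$ affine, such that
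\begin{itemize}
\item $S\setminus V$ is the support of an effective $\QQ$-divisor $D\sim_{\QQ}S|_S$;
\item the restriction of $\Diff_S(0)$ to $V$ is supported in $Z\times\{0\}$.
\end{itemize}
If there is no such subset, we call $(X,S)$ \emph{acylindrical}.
\end{definition}

For an affine Fano variety with $\Diff_S(0)=0$, these are the $(-K_S)$-polar cylinders of \cite{KPZ13,CPW16}. The inequality $\alpha(S,\Diff_S(0))\geqslant 1$ implies that $(X,S)$ is acylindrical. On the other hand, a boundary that has a polar cylinder is always the boundary of some affine variety with infinite-dimensional automorphism group (see Remark~\ref{remark:sharp}). So acylindricity is the weakest condition on the boundary alone that could control the automorphisms for all completions.

For a point of $S$, let $\widetilde{X}$ be the local index one cover of the $\QQ$-Cartier divisor $S$, and let $\widetilde{S}\subset\widetilde{X}$ be the preimage of $S$. We call $(X,S)$ \emph{quasi-smooth} if $\widetilde{S}$ is always smooth. We call it \emph{equisingular} if the germ $(\widetilde{X},\widetilde{S})$ is always analytically isomorphic to $(\widetilde{S}\times\CC,\widetilde{S}\times\{0\})$. Quasi-smooth pairs are equisingular, and so are all pairs that are locally quotients of a smooth pair by a finite group acting freely in codimension one. Our main result is

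\begin{theoremA*}
Let $(X,S)$ be an acylindrical completion. Suppose that $\dim X\leqslant 3$, or that $(X,S)$ is equisingular.
\begin{enumerate}
\item The group $\Aut(X\setminus S)$ is a linear algebraic group whose identity component is a torus, and $\Aut(X,S)$ has finite index in it.
\item If $S$ is Cartier, or if $(X,S)$ is quasi-smooth, then
$$
\Aut(X\setminus S)=\Aut(X,S).
$$
\end{enumerate}
\end{theoremA*}

The extra assumption in the second part cannot be omitted.

\begin{example}
\label{example:swap}
Let $X$ be the hypersurface $x^5y^5+z_1^2+z_2^3=0$ in $\PP(1,5,15,10,1)$ with coordinates $x,y,z_1,z_2,s$, and let $S$ be cut out by $s=0$. We check in Section~\ref{section:examples} that $X\setminus S$ is an affine Fano threefold and that $(X,S)$ is acylindrical. The involution of $X\setminus S$ that exchanges $x/s$ and $y/s^5$ does not belong to $\Aut(X,S)$.
\end{example}

Polar cylinders in Du Val del Pezzo surfaces were classified by Cheltsov, Park and Won \cite{CPW13,CPW16}. Together with their result, Theorem~A settles the problem for the complements considered in \cite[Section~4]{CDP}.

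\begin{theoremB*}
Let $S$ be a Du Val del Pezzo surface of degree $3$, $2$ or $1$, embedded as a hypersurface in $\PP=\PP^3$, $\PP(1,1,1,2)$ or $\PP(1,1,2,3)$, respectively. The following are equivalent:
\begin{enumerate}
\item $\Aut(\PP\setminus S)=\Aut(\PP,S)$;
\item the equality \eqref{eq:main} holds for every normal projective threefold $X$ that contains $S$ as an ample Cartier divisor with $S|_S$ proportional to $-K_S$;
\item $S$ has no $(-K_S)$-polar cylinder;
\item $S$ is a smooth cubic, or $K_S^2=2$ and all its singular points are of type $\mathrm{A}_1$, or $K_S^2=1$ and all its singular points are of types $\mathrm{A}_1$, $\mathrm{A}_2$, $\mathrm{A}_3$, $\mathrm{D}_4$.
\end{enumerate}
\end{theoremB*}

This contains Conjecture~\ref{conjecture:cubics}, which needs only the quasi-smooth case of Theorem~A. Most of the work goes into threefold pairs that are not equisingular. One may hope to remove the restriction on the dimension for these too, but this is impossible.

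\begin{theoremC*}
For every $n\geqslant 4$ there is an affine Fano variety $X\setminus S$ of dimension $n$ such that $S$ is Cartier, $(X,S)$ is acylindrical, and $\Aut(X,S)$ has infinite index in $\Aut(X\setminus S)$.
\end{theoremC*}

Let us compare these statements with earlier work. Park \cite{Pa22} proved that condition (3) of Theorem~B is equivalent to the absence of $\GG_a$-actions on $\PP\setminus S$. For smooth $S$ of degree $1$, condition (1) was deduced in \cite{CDP} from results of Grinenko. Identity components of automorphism groups of affine varieties without $\GG_a$-actions are studied in \cite{Pe26}, whereas the difficulty here lies in the group of components. When $X\setminus S$ is itself a cone, Theorem~A(1) follows from a theorem of Arzhantsev and Gaifullin \cite{AG17}.

Our proof does not use Noether--Fano inequalities. We compare the degenerations of $X\setminus S$ to the cones over two different boundaries, and we use the correspondence of Kishimoto, Prokhorov and Zaidenberg \cite{KPZ13} between cylinders and $\GG_a$-actions on cones. A vector field that is regular on one degeneration and has a pole on the other produces such an action (Lemma~\ref{lemma:key}). This is a variant of the known fact that a leading term of positive degree of a locally finite derivation is locally nilpotent (see \cite{FZ05}). In dimension three we apply the lemma repeatedly, rescaling a deformation of a Du Val singularity at each step. The rescaling follows the algebraic description of bubbling for K\"ahler--Einstein metrics given by de Borbon and Spotti \cite{dBS} and by Odaka \cite{Od24}.

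\section{Degree functions and locally nilpotent derivations}
\label{section:lnd}

We abbreviate ``locally nilpotent derivation'' to LND, and call a ring \emph{rigid} if it has no nonzero LND. We use the basic properties of LNDs freely (see \cite{Fr17}). In particular, if a finitely generated domain $B$ is rigid, then so is every localization $B_h$.

Let $(X,S)$ be a completion of $U=\Spec R$. Put $\delta=-\ord_S$ and
$$
R_j=\{g\in R\mid \delta(g)\leqslant j\},\qquad
\mathcal{R}=\bigoplus_{j\geqslant 0}R_jt^j,\qquad A=\mathcal{R}/t\mathcal{R}.
$$
The ring $\mathcal{R}$ is the section ring of $S$, so it is normal and finitely generated, and $X=\Proj\mathcal{R}$. Thus an automorphism of $U$ lies in $\Aut(X,S)$ exactly when it preserves $\delta$. The ring $A$ is a graded domain with $\Proj A=S$. We call $C=\Spec A$ the \emph{cone} of $(X,S)$, and we write $\bar{g}\in A$ for the leading form of $g\in R$.

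For a non-constant $f\in R$, let $X_f$ be the complement of the support of the effective divisor $\dv(f)+\delta(f)S$. These affine open sets form a basis of neighbourhoods of every point of $S$. The cyclic cover
\begin{equation}
\label{eq:cover}
\widetilde{X}_f=\Spec\mathcal{R}/(ft^{\delta(f)}-1)\longrightarrow X_f
\end{equation}
is locally a disjoint union of copies of the index one cover of $S$. Hence $C\setminus\{0\}$ is locally $\widetilde{S}\times\GG_m$, and in particular it is normal. Moreover, the order of the stabilizer in $\GG_m$ of a point of $C\setminus\{0\}$ is the Cartier index of $S$ at its image. So the components of $\Diff_S(0)$ correspond to the divisors in $C$ with nontrivial stabilizer.

The next lemma is the criterion of \cite{KPZ13}, with the different taken into account.

\begin{lemma}
\label{lemma:cylinder}
If $(X,S)$ is acylindrical, then $A$ is rigid. If it is not, then the normalization of $A$ is not rigid.
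\end{lemma}

\begin{proof}
Suppose that $A$ is not rigid. Then it has a homogeneous LND $\partial\ne0$. Let $B$ be its kernel, which is not $\CC$ because $\dim A\geqslant2$, and let $e$ be the greatest common divisor of the degrees that occur in $B$. Take a homogeneous $s\in A$ with $0\ne\partial s\in B$. Choose a homogeneous $h\in B$ of positive degree, divisible by $\partial s$, such that $B_h$ has a unit $u$ of degree $e$. Then $A_h=B_{(h)}[u^{\pm1},s]$, and $\deg s$ is prime to $e$. Therefore
$$
A_{(h)}=B_{(h)}\big[s^eu^{-\deg s}\big],
$$
and $\GG_m$ acts freely where $hs\neq0$. So $\{h\neq0\}\subset S$ is a polar cylinder.

Conversely, let $V\cong Z\times\Af^1$ be a polar cylinder. Then $V=\{h\neq0\}$ for a homogeneous $h\in A$ of positive degree, and this remains true if $Z$ is replaced by a principal open subset. By Demazure's description of normal graded rings \cite{De88}, we have
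$$
A_h=\bigoplus_{j\in\ZZ}H^0\big(V,\lfloor jL\rfloor\big)
$$
for a $\QQ$-divisor $L$ whose fractional part is supported in $Z\times\{0\}$. After shrinking $Z$, we may assume that $L$ is a multiple of $Z\times\{0\}$. Then $A_h$ is the tensor product of $\OO(Z)$ with the semigroup algebra of a half-plane in $\ZZ^2$. So $A_h\cong\OO(Z)[u^{\pm1},s]$ is not rigid.
\end{proof}

\begin{remark}
\label{remark:sharp}
Suppose that the boundary has a polar cylinder, and let $A^{\nu}$ be the normalization of $A$. Then $\Proj A^{\nu}[t]$ is a completion of $\Spec A^{\nu}$ with the same boundary, different and polarization. A nonzero LND of $A^{\nu}$, multiplied by the elements of its kernel, gives automorphisms of unbounded degree.

Suppose in addition that $X\setminus S$ is an affine Fano variety. Scale the divisor $D$ of Definition~\ref{definition:cylinder} so that $K_S+\Diff_S(0)+D\sim_{\QQ}0$. On a suitable resolution of $S$, a general fiber of the cylinder closes up to a curve $\PP^1$ with trivial normal bundle. It meets the different with degree less than $1$, and meets one divisor outside the cylinder, transversally and in one point. So this divisor has coefficient greater than $1$ in the crepant pullback of $\Diff_S(0)+D$. This standard argument shows that $\alpha(S,\Diff_S(0))<1$.
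\end{remark}

\begin{lemma}
\label{lemma:bounded}
Suppose that $A$ is rigid, and that there is an integer $M$ such that $\delta(\phi^*g)\leqslant M\delta(g)$ for all $\phi\in\Aut(U)$ and all $g\in R$. Then the conclusion of Theorem~A(1) holds. If $M=1$, then $\Aut(U)=\Aut(X,S)$.
\end{lemma}

\begin{proof}
Choose $j$ such that $R_j$ generates $R$. The translates of $R_j$ span a subspace $E$ of the finite-dimensional space $R_{Mj}$. Then $\Aut(U)$ is the stabilizer of $U\subset E^*$ in $\mathrm{GL}(E^*)$, so it is a linear algebraic group.

A nonzero derivation $\theta$ of $R$ induces a nonzero derivation $\bar\theta$ of $A$ of degree $e=\max_g(\delta(\theta g)-\delta(g))$. If $\theta$ is an LND, then so is $\bar\theta$. Hence $\Aut(U)$ contains no $\GG_a$, and its identity component is a torus. Let $\theta\neq0$ belong to the Lie algebra of this torus. For each $g$ the degrees $\delta(\theta^ig)$ are bounded, so $\bar\theta$ would be an LND if $e$ were positive. Thus $\theta$ preserves every $R_j$, and the torus lies in $\Aut(X,S)$.

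If $M=1$, the inequalities for $\phi$ and $\phi^{-1}$ show that $\phi$ preserves $\delta$.
\end{proof}

In what follows, \emph{semi-invariant} means that a group acts on the function or derivation in question through a character.

\begin{lemma}
\label{lemma:descent}
Let a finite abelian group $G$ act on a normal affine scheme $V$ of finite type, transitively on its components, so that $V\to V/G$ is \'etale in codimension one. If $\OO(V)$ has a semi-invariant LND $\partial\ne0$, then $\OO(V)^G$ is not rigid.
\end{lemma}

\begin{proof}
Take a semi-invariant $s$ with $h=\partial s\neq0$ and $\partial h=0$. Put $\sigma=s/h$ and $K=(\ker\partial)_h$. Then $\OO(V)_h=K[\sigma]$, and $K$ is the ring of functions on the divisor $\sigma=0$. The stabilizer of a general point of this divisor acts trivially on the component of $V$ through that point, so it fixes $\sigma$. Hence the character of $\sigma$ occurs in the functions on a general orbit in this divisor, and therefore it is the character of some nonzero $k\in K$. Multiplying $k$ by a power of $h^{|G|}$, we may assume that $k\in\ker\partial$. Then $k\partial$ is a $G$-invariant LND, and it does not kill the invariant function $s^{|G|}$.
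\end{proof}

\begin{definition}
Let $G$ be a finite abelian group acting on $\Af^1=\Spec\CC[\tau]$ through a character. A \emph{$G$-modification} is a $G$-equivariant morphism $Y'\to Y$ of affine schemes, flat and of finite type over $\Af^1$, which is an isomorphism over $\tau\ne0$. Thus
$$
\OO(Y)\subset\OO(Y')\subset\OO(Y)[1/\tau].
$$
We denote the fibers over $\tau=0$ by $Y_0$ and $Y_0'$. The modification is \emph{rigid} if $\OO(Y_0')$ has no nonzero semi-invariant LND.
\end{definition}

\begin{lemma}
\label{lemma:key}
Let $Y'\to Y$ be a rigid $G$-modification. Every derivation $\theta$ of $\OO(Y)$ such that $\theta(\tau)\in\tau\OO(Y)$ preserves $\OO(Y')$.
\end{lemma}

\begin{proof}
Decomposing $\theta$ under $G$, we may assume that it is semi-invariant. Since $\OO(Y')$ is finitely generated, there is a least $e\geqslant0$ such that $\partial=\tau^e\theta$ preserves $\OO(Y')$. Suppose that $e>0$. Then $\partial$ induces a semi-invariant derivation of $\OO(Y_0')$, which is nonzero by the minimality of $e$. For every $j\in\ZZ$ we have
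$$
\partial\big(\tau^j\OO(Y)\big)\subset\tau^{j+e}\OO(Y).
$$
So every element of $\OO(Y')$ is sent by some power of $\partial$ into $\tau\OO(Y)\subset\tau\OO(Y')$. The induced derivation is therefore an LND, a contradiction.
\end{proof}

\begin{corollary}
\label{corollary:key}
Let $Y'\to Y$ be a rigid $G$-modification. Suppose that $Y_0$ is reduced and that $G$ permutes its irreducible components transitively. Then either $Y'=Y$, or $Y_0'$ is mapped into the singular locus of $Y_0$.
\end{corollary}

\begin{proof}
The ideal $J=\OO(Y)\cap\tau\OO(Y')$ defines the closure of the image of $Y_0'$. By Lemma~\ref{lemma:key}, it is preserved by all $\CC[\tau]$-derivations of $\OO(Y)$. Suppose that it vanishes at a smooth point $y$ of $Y_0$. Then $Y\to\Af^1$ is smooth at $y$, so these derivations generate the tangent sheaf of $Y_0$ at $y$. The proper ideal $J\OO_{Y_0,y}$ is thus preserved by all derivations, and hence is zero. So $J$ vanishes on one component of $Y_0$, and by transitivity $J=\tau\OO(Y)$.

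Now take $g\in\OO(Y')$ and the least $j\geqslant0$ with $\tau^jg\in\OO(Y)$. If $j>0$, then $\tau^jg\in J=\tau\OO(Y)$, against the choice of $j$. Hence $Y'=Y$.
\end{proof}

\section{Comparison of two completions}
\label{section:comparison}

In this section and the next, $(X,S)$ and $(X',S')$ are two completions of the same variety $U=\Spec R$, and \emph{$(X',S')$ is acylindrical}. Objects attached to $(X',S')$ are marked by a prime. We let $\ell$ be the Cartier index of $S'$.

The center of the valuation $\ord_{S'}$ on $X$ lies in $S$. Put
$$
m=\ord_{S'}(S)\in\QQ_{>0}.
$$
Applying $\ord_{S'}$ to the effective divisor $\dv(g)+\delta(g)S$, we get
\begin{equation}
\label{eq:degree}
\delta'(g)\leqslant m\,\delta(g)
\end{equation}
for every non-constant $g\in R$, with equality when $X_g$ meets the center. Our goal is to bound $m$.

Fix a closed point $p$ of the center and a non-constant $f\in R$ with $p\in X_f$. Write $m=a/b$ with positive integers $a$ and $b$, not necessarily coprime, and put $N=a\delta(f)=b\delta'(f)$. Substitute $t=\tau^a$ in $\mathcal{R}$ and $t'=\tau^b$ in $\mathcal{R}'$. By \eqref{eq:degree}, we obtain normal graded subrings $\mathcal{R}[\tau]\subset\mathcal{R}'[\tau]$ of $R[\tau]$, which agree after inverting $\tau$. Set
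$$
W=\Spec\mathcal{R}[\tau]/(f\tau^N-1),\qquad W'=\Spec\mathcal{R}'[\tau]/(f\tau^N-1).
$$
Explicitly,
$$
\OO(W)=\bigoplus_{j=0}^{N-1}\big\{g\in R_f\mid a\delta(g)\leqslant j\big\}\,\tau^j,
$$
and $\OO(W')$ is given by the same formula with $b\delta'$ in place of $a\delta$. The group $\bmu_N$ acts by scaling $\tau$, and $W'\to W$ is a $\bmu_N$-modification. It has the following properties.

\begin{itemize}
\item $W_0$ is the hypersurface $\bar f=1$ in $C$, and $\zeta\in\bmu_N$ acts on it as $\zeta^a\in\GG_m$. Likewise $W_0'$ is the hypersurface $\bar f=1$ in $C'$, and $\zeta$ acts on it as $\zeta^b$.
\item $W/\bmu_N=X_f$ and $W'/\bmu_N=X'_f$. In particular, $\bmu_N$ is transitive on the components of $W_0$ and on those of $W_0'$, and $W=W'$ implies $\delta=\delta'$.
\item The action map $\GG_m\times W\to\Spec\mathcal{R}[\tau]$ is \'etale, so $W$ and $W_0$ are normal. The map $W\to X_f$ is \'etale outside $S$, so $(W,W_0)$ is plt near $W_0$ by \cite[Proposition~5.20]{KM98}. The same holds for $(W',W_0')$.
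\end{itemize}

The open subset $\{\bar f\neq0\}$ of $C'$ is the quotient of $\GG_m\times W_0'$ by $\bmu_N$, where $\zeta$ acts on the first factor as $\zeta^{-b}$. The quotient map is \'etale. So Lemmas~\ref{lemma:cylinder} and~\ref{lemma:descent} show that \emph{the modification $W'\to W$ is rigid}.

\begin{theorem}
\label{theorem:equisingular}
If $(X,S)$ is quasi-smooth, then $\delta=\delta'$. If $(X,S)$ is equisingular, then $m\leqslant\ell$.
\end{theorem}

\begin{proof}
In the first case $W_0$ is smooth, so $W=W'$ by Corollary~\ref{corollary:key}.

Suppose that $(X,S)$ is equisingular. Consider the ideal of $\OO(\widetilde X_f)$ formed by the functions $\xi(t)$, where $\xi$ runs over all derivations. Derivations commute with passing to analytic local rings, so this ideal has no zeros on $t=0$. Choose $\xi$ with $\xi(t)\equiv1$ modulo $t$. We have $\OO(W)=\OO(\widetilde X_f)[\tau]/(\tau^a-t)$, and $at\xi$ extends to a derivation $\theta$ of this ring with $\theta(\tau)=\tau\xi(t)$. It satisfies
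$$
\theta\big(\OO(W)\big)\subset\tau\OO(W),\qquad \theta(\tau)\equiv\tau\ \bmod\ \tau^2.
$$
Averaging preserves these properties, so we may assume that $\theta$ is $\bmu_N$-invariant. By Lemma~\ref{lemma:key}, it induces a derivation of $B=\OO(W_0')$.

For every $j$, the operator $\theta+j$ maps $\tau^{-j}\OO(W)$ into $\tau^{-j+1}\OO(W)$. So for $g\in\OO(W')\cap\tau^{-j}\OO(W)$ with $j\geqslant0$ we have
$$
(\theta+1)\cdots(\theta+j)g\in\OO(W),\qquad \theta(\theta+1)\cdots(\theta+j)g\in\tau\OO(W).
$$
The second relation shows that the eigenspaces of $\theta$ define a grading $B=\bigoplus_{i\leqslant0}B_i$. The first shows that $B_0$ is contained in the image of $\OO(W_0)$, so $\bmu_a\subset\bmu_N$ acts trivially on $B_0$. The projection $B\to B_0$ is an equivariant surjection of rings, and hence $\bmu_a$ has a fixed point in $W_0'$. All stabilizers of $\GG_m$ on $C'\setminus\{0\}$ lie in $\bmu_\ell$. Therefore $a$ divides $b\ell$, and $m\leqslant\ell$.
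\end{proof}

\section{Threefolds and deformations of Du Val singularities}
\label{section:threefolds}

Let $\Pi\subset\mathrm{SL}_2(\CC)$ be a nontrivial finite subgroup. Write
$$
\CC[u,v]^\Pi=\CC[x_1,x_2,x_3]/(F_0),
$$
where $x_i$ is homogeneous of degree $w_i$ and $F_0$ has weighted degree $d$. The list of Du Val singularities shows that $w_i\leqslant d/2$, and that the Milnor algebra of $F_0$ has a basis of monomials $g_1,\ldots,g_\mu$ of degrees $d_j<d$. The quadratic part of $F_0$ has rank at least $2$ in type $\mathrm{A}$. In the other types it has rank $1$, and completing the square gives $F_0=x_1^2+F_1(x_2,x_3)$ with $F_1$ of multiplicity $3$.

By an \emph{ALE surface} of this type we mean a surface $O=\{\Phi=0\}\subset\Af^3$ such that $\Phi-F_0$ has weighted degree less than $d$. We use the following classical facts; see \cite[Sections~6.5 and~8.7]{Sl80} for the first and \cite{Br88} for the second.

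\begin{enumerate}
\item[(F1)] The surface $O$ has Du Val singularities. The disjoint union of their Dynkin diagrams is obtained from the diagram of $F_0$ by deleting vertices. At least one vertex is deleted if $\Phi=F_0+\sum c_jg_j$ and some $c_j$ is nonzero.
\item[(F2)] The topological Euler characteristic $\chi(O)$ equals $1+\mu-\sum\mu_i$, where the $\mu_i$ are the Milnor numbers of the singular points. So $1\leqslant\chi(O)\leqslant\mu+1$.
\item[(F3)] In type $\mathrm{A}$, the surface $O$ is isomorphic to a surface $x_1x_2=P(x_3)$, so $\OO(O)$ is not rigid.
\end{enumerate}

We also need two operations on rigid $G$-modifications $Y'\to Y$.

\emph{Base change.} We may replace $\tau$ by a root $\tau^{1/k}$. The group is then replaced by the abelian group of pairs $(\gamma,\zeta)\in G\times\CC^*$ such that $\gamma$ multiplies $\tau$ by $\zeta^k$. The special fibers do not change, and the new group acts on them through $G$. An element $\gamma$ that fixes $\tau$ will be identified with $(\gamma,1)$.

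\emph{Localization.} Suppose that $G$ is transitive on the components of $Y_0'$, and that $Y_0'$ is mapped onto the orbit of a point $c$ with stabilizer $G_c$. Invert a $G_c$-invariant function on $Y$ that is nonzero at $c$ and vanishes on the rest of the orbit. We obtain a $G_c$-modification in which $Y_0'$ is replaced by the preimage of $c$, and $G_c$ is transitive on the components of this preimage. This modification is again rigid. Indeed, every character of $G_c$ extends to $G$, so a semi-invariant LND on the preimage of $c$ extends by translation to a semi-invariant LND on $Y_0'$.

\begin{lemma}
\label{lemma:bubble}
Let $Y'\to Y$ be a rigid $G$-modification. Suppose that $Y_0'$ is a normal surface, that $G$ is transitive on its components, and that $Y_0'$ is mapped to a single point $c$, which is a Du Val singular point of $Y_0$. Then, after a base change, there is a factorization $Y'\to Y^1\to Y$ into $G$-modifications such that
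\begin{enumerate}
\item $Y^1_0$ is an ALE surface of the same type as $c$, and $G$ acts on it by diagonal matrices;
\item either $Y'=Y^1$, or $Y_0'$ is mapped onto an orbit of singular points of $Y^1_0$ whose Milnor numbers add up to less than that of $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose coordinates. The completed local ring of $Y_0$ at $c$ is $\CC[[u,v]]^\Pi$. The lifts of the elements of $G$ to $\CC[[u,v]]$ form a finite group, which we may assume to act linearly. So the homogeneous generators $x_i$, and with them $F_0$, can be chosen semi-invariant. Lift the $x_i$ to semi-invariant elements of $\widehat\OO_{Y,c}$. By flatness,
$$
\widehat\OO_{Y,c}=\CC[[x_1,x_2,x_3,\tau]]/(F),
$$
where $F$ is semi-invariant and $F\equiv F_0$ modulo $\tau$. For $k=1,2,\ldots$ in turn, write the coefficient of $\tau^k$ in $F$ as a linear combination of the $g_j$ plus $\sum h_i\,\partial F_0/\partial x_i$, where $\tau^kh_i$ has the same character as $x_i$. The substitution $x_i\mapsto x_i-\tau^kh_i$ removes the second summand. In the limit we obtain semi-invariant coordinates in which
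$$
F=F_0+\sum_{j=1}^{\mu}a_j(\tau)g_j,\qquad a_j\in\tau\CC[[\tau]].
$$

Since $Y_0'$ is reduced, the ideal of $c$ is contained in $\tau\OO(Y')$. So $\widehat\OO_{Y,c}$ maps to the $\tau$-adic completion of $\OO(Y')$. Let $\nu_i\geqslant1$ be the $\tau$-adic order of the image of $x_i$. If all $\nu_i$ were infinite, then $\OO(Y)$ would be mapped into $\CC[[\tau]]$. The same would then hold for $\OO(Y')\subset\OO(Y)[1/\tau]$, which is impossible since $Y_0'$ is a surface. Hence
$$
\rho=\min\left\{\min_i\frac{\nu_i}{w_i},\ \min_j\frac{\ord_\tau a_j}{d-d_j}\right\}
$$
is a positive rational number. After a base change it is an integer.

Give $\tau$ weight $1$ and $x_i$ weight $\rho w_i$. Let $I_k\subset\OO(Y)$ be the preimage of the ideal of $\widehat\OO_{Y,c}$ generated by the monomials of weight at least $k$. These ideals are $G$-invariant, they are primary to the ideal of $c$ for $k>0$, and they form a finitely generated Rees algebra. By the choice of $\rho$, we have $I_k\subset\tau^k\OO(Y')$. Define $Y^1$ by
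$$
\OO(Y^1)=\bigcup_{k\geqslant0}\tau^{-k}I_k\subset\OO(Y').
$$
Let $c_j$ be the coefficient of $\tau^{\rho(d-d_j)}$ in $a_j$. Then
$$
\bigoplus_{k\geqslant0} I_k/I_{k+1}=\CC[x_1,x_2,x_3,\tau]\Big/\Big(F_0+\sum c_j\tau^{\rho(d-d_j)}g_j\Big).
$$
The ring $\OO(Y^1_0)$ is the direct limit of the spaces $I_k/I_{k+1}$ under multiplication by $\tau$, so it is obtained from this graded ring by setting $\tau=1$. Thus $Y^1_0$ is the ALE surface $F_0+\sum c_jg_j=0$ in the semi-invariant coordinates $x_i/\tau^{\rho w_i}$. This proves (1).

Suppose that $Y'\ne Y^1$. By Corollary~\ref{corollary:key}, the surface $Y_0'$ is mapped onto an orbit of singular points of $Y^1_0$. If all $c_j$ vanish, then the only singular point is the origin. But in that case $\rho=\nu_i/w_i$ for some $i$, so $x_i/\tau^{\rho w_i}$ is not identically zero on $Y_0'$. This is a contradiction. So some $c_j$ is nonzero, and (2) follows from (F1).
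\end{proof}

The next lemma is needed only for Cartier boundaries.

\begin{lemma}
\label{lemma:free}
Let $G$ be a finite group of diagonal matrices that preserves an ALE surface $O$. Suppose that no nontrivial element of $G$ fixes a curve in $O$ pointwise, and that some character $\psi\ne1$ of $G$ is trivial on all elements that have a fixed point in $O$. Then $\OO(O)$ has a nonzero semi-invariant LND.
\end{lemma}

\begin{proof}
The origin is not in $O$, so the equation $\Phi$ and all its monomials are $G$-invariant. Let $\chi_i$ be the character of $x_i$. The following two remarks remain valid after any equivariant weighted homogeneous change of coordinates.
\begin{enumerate}
\item[(i)] Any two of the $\chi_i$ generate the character group of $G$, because each coordinate plane meets $O$ in a curve.
\item[(ii)] If $F_0$ contains a pure power of $x_i$, then $\psi$ is a power of $\chi_i$, because the $x_i$-axis meets $O$.
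\end{enumerate}
Let $q$ be the quadratic part of $F_0$. It involves only variables of weight $d/2$.

Suppose that $q$ has rank $1$. We may assume that $F_0=x_1^2+F_1(x_2,x_3)$. By (ii), the character $\psi=\chi_1$ has order $2$, and $F_1$ contains no pure power of a variable whose character has odd order. In particular it contains neither $x_2^3$ nor $x_3^3$, so we may assume that it contains $x_2^2x_3$. Then $\chi_3=\chi_2^{-2}$. By (i), the character group is generated by $\chi_2$, and also by $\chi_1$ and $\chi_2^2$. So its order is not divisible by $4$, and $\chi_3$ has odd order. Hence $F_1$ contains no pure power of $x_3$. Since its singularity is isolated, it contains a monomial $x_2x_3^k$. But then the generator $\chi_2$ has odd order, which is absurd.

Thus $q$ has rank at least $2$. We claim that, in suitable equivariant coordinates, it contains $x_1x_2$ but not $x_1^2$. This is clear if $q$ involves a variable with $\chi_i^2\ne1$. Otherwise $q$ can be diagonalized equivariantly, say $q=x_1^2+x_2^2+\lambda x_3^2$. Then $\chi_1=\psi=\chi_2$ by (ii), and we can replace $x_1^2+x_2^2$ by $x_1x_2$. This proves the claim.

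Considering weights, we now see that $\Phi=x_1y+H(x_2,x_3)$, where $y=\lambda'x_2+P(x_3)$ and $\lambda'\ne0$. In the semi-invariant coordinates $x_1,y,x_3$, the derivation
$$
y\frac{\partial}{\partial x_3}-\frac{\partial H}{\partial x_3}\frac{\partial}{\partial x_1}
$$
is the required LND.
\end{proof}

We return to the two completions of Section~\ref{section:comparison}, and suppose that $\dim U=3$. The surface germs $\widetilde{S}$ attached to $(X,S)$ have quotient singularities, and they are smooth at all but finitely many points of $S$. Let $\nu$ be the largest order of their local fundamental groups.

\begin{theorem}
\label{theorem:threefolds}
One has $m\leqslant2\nu\ell$. If $S'$ is Cartier, then $m\leqslant1$.
\end{theorem}

\begin{proof}
We first pass to the canonical cover. Fix a nonzero rational $3$-form $\omega$ on $X$, and a positive integer $r$ such that $r(K_X+S)$ is Cartier at $p$. Choose $f$ so that on $X_f$ we have
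$$
r\big(\dv(\omega)+S\big)=-\dv(h)
$$
for a rational function $h$. Choose $a$ and $b$ so that $r$ divides $b$. Let $Y$ and $Y'$ be the normalizations of $W$ and $W'$ in the algebra obtained by adjoining an element $\eta$ with $\eta^r=h$. Then $Y'\to Y$ is a $G$-modification for
$$
G=\bmu_N\times\bmu_r.
$$

The divisors of $h$ on $W$ and on $W'$ are divisible by $r$. Along $W_0'$ this holds because $W'\to X'_f$ has ramification index $b$ there. So $\bmu_r$ acts on $Y$ and on $Y'$ freely in codimension one, with quotients $W$ and $W'$. Hence $(Y,Y_0)$ and $(Y',Y_0')$ are plt near their special fibers, and $Y_0$ and $Y_0'$ are normal. The group $G$ is transitive on the components of each of them.

The schemes $W$ and $W'$ are smooth at the smooth points of their special fibers. By purity of the branch locus, the quotient maps $Y_0\to W_0$ and $Y_0'\to W_0'$ are \'etale in codimension one. Lemma~\ref{lemma:descent}, applied to $\GG_m\times Y_0'$, now shows that $Y'\to Y$ is rigid. Finally, the form $\Omega=\tau\eta\omega$ generates the canonical sheaf of $Y$, and $\bmu_r$ acts on it through a faithful character. By adjunction, $Y_0$ has Du Val singularities. Their local fundamental groups have order at most $\nu$, so their Milnor numbers are less than $\nu$.

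If $Y'=Y$, then $\delta=\delta'$ and $m=1$. Otherwise Corollary~\ref{corollary:key} shows that $Y_0'$ is mapped onto the orbit of a singular point $c_0\in Y_0$. Let $G_0\subset G$ be its stabilizer, and let $V\subset Y_0'$ be its preimage.

Localize at $c_0$ and apply Lemma~\ref{lemma:bubble}. If the second alternative of Lemma~\ref{lemma:bubble}(2) occurs, localize at a point of the orbit obtained and repeat. The Milnor numbers decrease, so the process stops. It gives Du Val points $c_0,\ldots,c_e$ with Milnor numbers $\mu_0,\ldots,\mu_e$. For $i\geqslant1$, the point $c_i$ lies on the ALE surface $Y^i_0$, in an orbit of some length $k_i$ with $k_i\mu_i<\mu_{i-1}$. At the last step we find that one component $O$ of $V$ is an ALE surface of the same type as $c_e$. Its stabilizer $G_O\subset G_0$ acts on it diagonally, and
\begin{equation}
\label{eq:no-lnd}
\text{$\OO(O)$ has no nonzero $G_O$-semi-invariant LND.}
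\end{equation}
The surface $V$ consists of $k=k_1\cdots k_e$ disjoint copies of $O$, and $k\mu_e\leqslant\mu_0$. So (F2) gives
$$
1\leqslant\chi(V)\leqslant k(\mu_e+1)\leqslant2\mu_0<2\nu.
$$

Consider the character $\psi(\zeta,\xi)=\zeta^{b\ell}$ of $G$. An element $(\zeta,\xi)$ acts on $W_0'\subset C'\setminus\{0\}$ as $\zeta^b$. Hence $\psi$ is trivial on every element that has a fixed point in $Y_0'$. So the length of every $G_0$-orbit in $V$ is divisible by $|\psi(G_0)|$. Stratifying $V$ by stabilizers, we see that $|\psi(G_0)|$ divides $\chi(V)$. On the other hand, $\bmu_a$ acts trivially on $W_0=Y_0/\bmu_r$, so the image of $G_0$ in $\bmu_N$ contains $\bmu_a$. Therefore
\begin{equation}
\label{eq:bound}
\frac{m}{\ell}\leqslant\frac{a}{\gcd(a,b\ell)}\leqslant|\psi(G_0)|\leqslant\chi(V)<2\nu.
\end{equation}
This proves the first assertion. From now on we assume that $\ell=1$.

\medskip
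\emph{Claim 1.} The character $\psi$ is trivial on $G_O$.
\medskip

An element of $G_O$ with a fixed point in $O$ lies in $\ker\psi$, so it acts trivially on $W_0'$. The map $O\to W_0'$ is \'etale in codimension one. So an element that fixes a curve pointwise acts trivially on $O$. If the claim were false, then Lemma~\ref{lemma:free} would apply to the image of $G_O$ in $\Aut(O)$. This contradicts \eqref{eq:no-lnd}.

\medskip
\emph{Claim 2.} If $k>1$, then $O$ is of type $\mathrm{A}$ and $G_O\cap\bmu_r$ is trivial.
\medskip

Take $i$ with $k_i>1$. A connected Dynkin diagram has at most one branch vertex. So (F1) shows that $c_i$ is of type $\mathrm{A}$, and then so are $c_{i+1},\ldots,c_e$ and $O$.

Suppose that $1\ne\gamma\in G_O\cap\bmu_r$. Then $\gamma$ acts on $Y^i$ and fixes $\tau$ and $c_i$. It cannot fix a curve in $Y^i_0$ pointwise. Indeed, $Y^i\to\Af^1$ is smooth at a general point of such a curve, so the fixed locus of $\gamma$ would be smooth over $\Af^1$ there, of positive relative dimension. This is impossible, since $\bmu_r$ acts freely in codimension one over $\tau\ne0$.

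Our groups are abelian, so $\gamma$ fixes all $k_i$ points of the orbit of $c_i$. Hence its fixed subspace in $\Af^3$ is nonzero. By the previous paragraph, this subspace is a line not contained in $Y^i_0$. So the equation $\Phi$ of $Y^i_0$ is $\gamma$-invariant, and we may assume that
$$
\gamma=\mathrm{diag}(\lambda_1,\lambda_2,1),\qquad\lambda_1,\lambda_2\ne1.
$$
The same applies to $\gamma^2$ unless $\gamma^2=1$. So if one of the $\lambda_j$ equals $-1$, then both do. The Hessian form of $\Phi$ at $c_i$ is $\gamma$-invariant and has rank at least $2$, so it contains one of $x_1x_2$, $x_1^2$, $x_2^2$. In every case we get $\lambda_1\lambda_2=1$.

Thus $\gamma$ preserves the residue of $dx_1\wedge dx_2\wedge dx_3/\Phi$. By adjunction, it acts trivially on the fiber at $c_i$ of the canonical sheaf of $Y^i$, which is normal and Gorenstein there. But $\Omega$ generates this sheaf over $\tau\ne0$, so $\tau^j\Omega$ generates it near $c_i$ for some $j\in\ZZ$. Since $\gamma$ multiplies $\tau^j\Omega$ by a nontrivial root of unity, we have a contradiction. Claim~2 is proved.

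\medskip
Suppose that $k>1$. By Claim~2, the quotient map $Y_0'\to W_0'$ sends $O$ isomorphically onto a component of $W_0'$. By Claim~1, the group $G_O$ acts trivially on $W_0'$, and hence on $O$. Since $O$ is of type $\mathrm{A}$, (F3) contradicts \eqref{eq:no-lnd}.

So $k=1$ and $G_0=G_O$. Now Claim~1 and \eqref{eq:bound} give $m\leqslant1$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
In dimension two the curves $\widetilde{S}$ are normal, so every completion is quasi-smooth. Let $\phi\in\Aut(U)$. Composing the embedding $U\subset X$ with $\phi$ gives a second acylindrical completion $(X',S')\cong(X,S)$ of $U$, with $\delta'(g)=\delta(\phi^*g)$. By Theorems~\ref{theorem:equisingular} and~\ref{theorem:threefolds}, the number $m$ in \eqref{eq:degree} is bounded independently of $\phi$. Under the assumptions of (2) it is at most $1$. It remains to apply Lemmas~\ref{lemma:cylinder} and~\ref{lemma:bounded}.
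\end{proof}

Applying the same bounds in both directions, we also obtain

\begin{corollary}
Let $(X,S)$ and $(X',S')$ be acylindrical completions with Cartier boundaries. Suppose that both are three-dimensional, or that both are equisingular. Then every isomorphism $X\setminus S\cong X'\setminus S'$ extends to an isomorphism $X\cong X'$.
\end{corollary}

\section{Del Pezzo boundaries}
\label{section:del-Pezzo}

\begin{proof}[Proof of Theorem~B]
The equivalence of (3) and (4) is \cite[Theorem~1.5]{CPW16}.

Assume (3), and let $X$ be as in (2). Since $S$ is a Cartier divisor with Du Val singularities, $X$ is Gorenstein along $S$ and $\Diff_S(0)=0$. By inversion of adjunction \cite[Theorem~5.50]{KM98}, the pair $(X,S)$ is plt near $S$. So it is an acylindrical completion, and Theorem~A gives (2).

The sheaves $\OO(3)$, $\OO(4)$ and $\OO(6)$ are invertible on the three respective spaces $\PP$, and $-K_S=\OO_S(1)$. So (2) implies (1).

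Finally, suppose that (3) fails. By \cite[Theorem~C]{CDP}, the variety $\PP\setminus S$ contains an open $\Af^1$-cylinder. Its class group is finite, so its coordinate ring has a nonzero LND $\partial$ by \cite[Proposition~2]{DK15}. The automorphisms $\exp(g\partial)$ with $g\in\ker\partial$ have unbounded degree, so (1) fails.
\end{proof}

\begin{corollary}
Conjecture~\ref{conjecture:cubics} holds, and in both cases the group $\Aut(X\setminus S)$ is finite.
\end{corollary}

\begin{proof}
Apply Theorem~B to a smooth cubic surface, and recall that a smooth cubic surface or threefold has only finitely many automorphisms.
\end{proof}

\section{Non-extendable automorphisms}
\label{section:examples}

In this section we verify Example~\ref{example:swap} and prove Theorem~C. Put
$$
g=z_1^2+z_2^3+z^5,\qquad c=z_1z_2z.
$$
The ring $E=\CC[z_1,z_2,z]/(g)$ is known to be factorial and rigid (for rigidity see \cite{KZ00}). We begin with two standard lemmas.

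\begin{lemma}
\label{lemma:suspension}
Let $B$ be a rigid finitely generated domain, and let $0\neq h\in B$. Then the domain $B[u,v]/(uv-h)$ is rigid.
\end{lemma}

\begin{proof}
Grade this ring by $\deg u=1$, $\deg v=-1$ and $\deg B=0$. It suffices to consider a homogeneous LND $\partial$, and by symmetry we may assume that its degree $j$ is non-negative. Then $u$ divides $\partial u$, so $\partial u=0$. Hence $u^{-j}\partial$ restricts to an LND of $B$. This restriction is zero, and so $\partial=0$.
\end{proof}

\begin{lemma}
\label{lemma:Newton}
Let $\Phi\in\CC[y_1,\ldots,y_k,s]$ be an irreducible polynomial, other than a monomial, whose monomials have linearly independent exponent vectors. For non-negative weights $w$ on the variables, let $w(\Phi)$ be the least weight of a monomial of $\Phi$. Suppose that
$$
w(\Phi)<w(y_1)+\cdots+w(y_k)
$$
whenever the right-hand side is positive. Then $\widehat X=\{\Phi=0\}\subset\Af^{k+1}$ is normal, and the pair $(\widehat X,\{s=0\})$ is plt.
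\end{lemma}

\begin{proof}
By linear independence, every nonempty partial sum of the terms of $\Phi$ defines a smooth or empty hypersurface in the torus. Take a toric resolution of $\Af^{k+1}$ whose fan refines the normal fan of the Newton polyhedron. The proper transform of $\widehat X$ is then smooth and transversal to the toric strata. Each exceptional divisor corresponds to a primitive weight $w$ with $\sum w(y_i)>0$. Its log discrepancy with respect to $(\Af^{k+1},\widehat X+\{s=0\})$ is $\sum w(y_i)-w(\Phi)>0$. So $(\Af^{k+1},\widehat X)$ is plt, and $\widehat X$ is normal. Restricting the crepant pullback to the proper transform of $\widehat X$ gives the last assertion.
\end{proof}

We will check the hypothesis using the inequality
\begin{equation}
\label{eq:platonic}
w(g)\leqslant\frac{30}{31}\big(w(z_1)+w(z_2)+w(z)\big),
\end{equation}
which follows from $\frac12+\frac13+\frac15=\frac{31}{30}$.

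Consider Example~\ref{example:swap}. Its equation is $g=0$ with $z=xy$, so Lemma~\ref{lemma:Newton} applies by \eqref{eq:platonic}. The group $\GG_m$ acts on the affine cone over $X$ freely in codimension one. Hence $(X,S)$ is plt by \cite[Proposition~5.20]{KM98}, and $-(K_X+S)=\OO_X(1)$. Both $\OO(X\setminus S)$ and the ring $A$ are isomorphic to $E[x,y]/(xy-z)$. This ring is factorial by Nagata's criterion, because $x$ is prime and inverting it gives $E[x^{\pm1}]$. So $X$ is $\QQ$-factorial of Picard rank $1$. The ring is also rigid by Lemma~\ref{lemma:suspension}, so $(X,S)$ is acylindrical by Lemma~\ref{lemma:cylinder}.

Now fix $n\geqslant4$ and put $e=n-3$. Substitute
$$
z=z_3\cdots z_{n-1}
$$
in $g$ and $c$. Give $x$ and $y$ weight $e$, give $z_1$, $z_2$ and $s$ the weights $30e$, $20e$ and $60e$, and give each of $z_3,\ldots,z_{n-1}$ weight $12$. In the corresponding weighted projective space, let $X$ be the hypersurface of degree $62e$ defined by
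$$
\Phi=s(x^2+y^2)+xyg+c=0.
$$
Let $S\subset X$ be the divisor $s=0$. Denote by $\widehat X$ and $\widehat S$ the corresponding affine cones. Both are irreducible, and $\dim X=n$.

\begin{theorem}[Theorem~C]
The complement $X\setminus S$ is an affine Fano variety, the divisor $S$ is Cartier, and $(X,S)$ is acylindrical. There is an automorphism of $X\setminus S$ none of whose positive powers lies in $\Aut(X,S)$.
\end{theorem}

\begin{proof}
Every weight divides $60e$, so $S$ is Cartier.

\medskip
\emph{Claim 1.} The pair $(X,S)$ is plt and $-(K_X+S)$ is ample.
\medskip

The exponent vectors of the six monomials of $\Phi$ are linearly independent, because $\frac12+\frac13+\frac15\neq0$. If some $z_i$ has positive weight, then \eqref{eq:platonic} gives
$$
w(\Phi)\leqslant w(xyg)<w(x)+w(y)+\sum w(z_i).
$$
Otherwise $w(\Phi)=w(c)=0$. So $(\widehat X,\widehat S)$ is plt by Lemma~\ref{lemma:Newton}, and in particular $\widehat S$ is normal.

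The stabilizer in $\GG_m$ of a point can exceed the kernel of the action only if $x=y=0$, or if $n\geqslant5$ and $z_3=\cdots=z_{n-1}=0$. These loci have codimension at least two both in $\widehat X$ and in $\widehat S$. So $(X,S)$ is plt, and adjunction gives $-(K_X+S)=\OO_X(64e-62e)$, which is ample.

\medskip
\emph{Claim 2.} The variety $X$ is $\QQ$-factorial of Picard rank $1$.
\medskip

We have $X\setminus S=T/\bmu_{60e}$, where $T$ is the normal hypersurface
$$
x^2+gxy+y^2+c=0.
$$
It suffices to show that $\mathrm{Cl}(T)$ is a torsion group. Project $T$ to the affine space with coordinates $z_1,\ldots,z_{n-1}$. All fibers are curves. Note that $P^2-4$ is never a square for a non-constant polynomial $P$. So the generic fiber is a smooth affine conic whose two points at infinity are conjugate, and its class group is finite.

The fiber over the generic point of a prime divisor can be reducible only if the divisor is $z_i=0$ or $g=\pm2$. On $z_i=0$ the polynomial $g^2-4$ is not a square, so $x^2+gxy+y^2$ is irreducible. Over $g=\pm2$ the fiber is $(x\pm y)^2=-c$, and $-c$ is not a square there because it has a simple zero along $z_1=0$. Hence every vertical prime divisor of $T$ is the support of a principal divisor. This proves the claim.

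\medskip
\emph{Claim 3.} The completion $(X,S)$ is acylindrical.
\medskip

For the moment, regard $z$ as a variable again. We first show that
$$
B=\CC[z_1,z_2,z,u]/(ug+c)
$$
is rigid. Consider the complete intersection
$$
Q=\CC[\tau,z_1,z_2,z,u,v]/(g-\tau v,\ uv+c).
$$
The ring $Q/\tau Q=E[u,v]/(uv+c)$ has dimension $3$, so $\tau$ is not a zero divisor. We have $Q[1/\tau]\cong B[\tau^{\pm1}]$, so $Q$ is a domain. Given a nonzero LND of $B$, extend it $\CC[\tau^{\pm1}]$-linearly, and multiply it by $\tau^j$ for the least $j\in\ZZ$ such that the product preserves $Q$. The product induces a nonzero LND of $Q/\tau Q$. This contradicts Lemma~\ref{lemma:suspension}, so $B$ is rigid.

The ring $\OO(\widehat S)$ is obtained from $B$ by the substitutions $u=xy$ and $z=z_3\cdots z_{n-1}$. So it is rigid, by repeated use of Lemma~\ref{lemma:suspension}. The cone of $(X,S)$ is the normal variety $\widehat S/\bmu_{60e}$, and the quotient map is \'etale in codimension one. So an LND of the cone extends to a derivation of $\OO(\widehat S)$. This extension is an LND by Vasconcelos' theorem on integral extensions (see \cite{Fr17}). Hence the cone is rigid, and the claim follows from Lemma~\ref{lemma:cylinder}.

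\medskip
Finally, $T$ has the two Vieta involutions $x\mapsto-x-gy$ and $y\mapsto-y-gx$. They commute with $\bmu_{60e}$, so they descend to $X\setminus S$. One of their two compositions is the automorphism $\phi$ that fixes all $z_i$ and satisfies
$$
\phi^*x=(g^2-1)x+gy,\qquad\phi^*y=-gx-y.
$$
By induction, the part of highest weight of $(\phi^j)^*x$ is $g^{2j}x$, which does not vanish identically on $\widehat S$. So for $j\geqslant1$ the function $(\phi^j)^*x^{60e}$ on $X\setminus S$ has a pole along $S$ of higher order than $x^{60e}$ has. Therefore $\phi^j\notin\Aut(X,S)$.
\end{proof}

\end{document}
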